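\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\dist}{dist}

\title{\bf Multiple elliptic hypergeometric series\\ with $E_8$ symmetry\\
{\large --- General solutions of the elliptic Painlev\'e equation ---}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A multiple elliptic hypergeometric series in eight variables, summed over four strict partitions, is built from elliptic Cauchy determinants. A duality transformation is proved, which makes the series invariant under the Weyl group of type $E_8$. This yields an explicit $\tau$-function with two constants of integration for the elliptic Painlev\'e equation. Under an arithmetic condition on the step, the $\tau$-function converges and represents every solution starting near the elliptic curve in the space of initial values. The condition is shown to be optimal.
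\end{abstract}

\section*{Introduction}

In this paper we construct general solutions of the elliptic Painlev\'e equation, which stands at the top of Sakai's classification \cite{Sa} of discrete and continuous Painlev\'e equations. With $[z]$ denoting the Weierstrass sigma function and $\delta$ the step, their $\tau$-function is
\[
\tau(x)=\sum_{k=0}^{\infty}Q^k\,\Big[\,c+\frac{x_1^2+\cdots+x_8^2}{2\delta}-k\delta\,\Big]\,E_k(x).
\]
Here $c$ and $Q$ are the constants of integration, and $E_k(x)$ is the finite multiple elliptic hypergeometric sum \eqref{eq:E}. The key result is a {\em duality transformation}, by which $E_k$ is invariant under the Weyl group $W(E_8)$ (Theorem \ref{thm:dual}). From it we deduce all the bilinear equations of the elliptic Painlev\'e system (Theorem \ref{thm:Hirota}).

The series converges for small $Q$ if the distance from $n\delta$ to the period lattice decays at most exponentially in $n$ (Theorem \ref{thm:conv}). For generic parameters, $(c,Q)$ are then coordinates on a full neighborhood of the elliptic curve in the space of initial values, and they are conserved by the dynamics (Theorem \ref{thm:gen}). This is the sense in which our solutions are general; we make no claim about initial values far from the curve. If the arithmetic condition fails, then for almost all parameters no such coordinates exist (Theorem \ref{thm:div}).

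Our starting point is the work of Kajihara and Noumi \cite{KN}, who derived duality and Bailey transformations from the Cauchy determinant. They hoped that this determinant would explain the symmetry behind such transformations, and recalled that the Bailey transformation reflects a Cremona transformation acting on hypergeometric solutions of the elliptic Painlev\'e equation. Those solutions \cite{KMNOY, Ra, No} exist only when the parameters lie on a reflection hyperplane, and their symmetry is $W(E_7)$. Theorem \ref{thm:dual} is the counterpart of the Bailey transformation when all eight parameters are free.

Series for general $\tau$-functions were discovered by Gamayun, Iorgov and Lisovyy \cite{GIL} for the sixth Painlev\'e equation. Their formula was proved in \cite{ILT} and, by expanding a Fredholm determinant into Cauchy determinants, in \cite{GL}. For $q$-analogues see \cite{BS, JNS}. In the elliptic case, a formula of this kind is expected to involve the partition function of E-strings \cite{MY, BGT}; to our knowledge none has been established. We expect $E_k$ to be the unrefined elliptic genus of $k$ E-strings \cite{KKLPV}, for which sums over Young diagrams have been proposed (see \cite{NZ, KLNY}). That identification is neither proved nor used here.

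We also remark that the existence of coordinates such as $(c,Q)$ follows from Arnold's theorem on neighborhoods of elliptic curves \cite{Ar} when $\delta$ is Diophantine. For Sakai's surfaces our results make these coordinates explicit and determine the sharp arithmetic condition, which turns out to be weaker even than Brjuno's. It would be interesting to extend the construction to the elliptic Garnier systems.

\section{Cauchy determinants at the half periods}

We write $[z]=\sigma(z)$ for the sigma function of a lattice $\Omega=\Z\omega_1+\Z\omega_2$. It is odd, $\sigma'(0)=1$, and
\begin{equation}\label{eq:qp}
[z+\omega]=\epsilon_\omega\, e^{\eta_\omega(z+\omega/2)}\,[z]\qquad(\omega\in\Omega).
\end{equation}
Here $\eta_\omega$ is additive in $\omega$, and $\epsilon_\omega$ is $1$ for $\omega\in2\Omega$ and $-1$ otherwise. By the Legendre relation, $\eta_\omega\omega'-\eta_{\omega'}\omega$ lies in $2\pi\sqrt{-1}\,\Z$, and it is nonzero when $\omega,\omega'$ form a basis. We fix $\delta\notin\mathbb{Q}\omega_1+\mathbb{Q}\omega_2$ and put
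\[
[z]_k=[z][z+\delta]\cdots[z+(k-1)\delta].
\]
A double sign in an argument indicates a product, as in $[z\pm z']=[z+z'][z-z']$.

To the half period $\omega/2$ we attach the function
\[
\br{z}_\omega=e^{-\eta_\omega(z/2+\omega/8)}\,[z+\omega/2].
\]
{}From \eqref{eq:qp} and the Legendre relation we have
\begin{equation}\label{eq:br}
\begin{gathered}
\br{-z}_\omega=-\epsilon_\omega\br{z}_\omega,\qquad
\br{z+2\omega'}_\omega=e^{2\eta_{\omega'}(z+\omega')}\br{z}_\omega,\\
\br{z}_{\omega+2\omega'}=\epsilon_{\omega'}\,e^{(\eta_{\omega'}\omega-\eta_\omega\omega')/4}\,\br{z}_\omega ,
\end{gathered}
\end{equation}
where the factor in the last formula is a fourth root of unity.

Let $x=(x_1,\ldots,x_8)\in\C^8$. For $\nu=(\omega,j)$ with $\omega\in\Omega$ and $j=1,2,\ldots$, we set
\begin{equation}\label{eq:w}
\begin{gathered}
p_\nu=\frac{\omega+j\delta}{2},\qquad q_\nu=\frac{\omega-j\delta}{2},\qquad
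A_{\nu\mu}=\frac{[p_\nu-p_\mu][q_\nu-q_\mu]}{[p_\nu-q_\mu][q_\nu-p_\mu]},\\
\Pi_\nu(x)=\prod_{a=1}^{8}\prod_{i=1}^{j}
\Big\langle x_a+\Big(i-\frac{j+1}{2}\Big)\delta\Big\rangle_\omega,
\qquad
w_\nu(x)=\frac{\Pi_\nu(x)}{2\,[\delta]_j^2}.
\end{gathered}
\end{equation}
The quantities $\Pi_\nu$, $w_\nu$ and $A_{\nu\mu}=A_{\mu\nu}$ depend on $\omega$ only modulo $2\Omega$. We therefore take
\[
I=\{0,\omega_1,\omega_2,\omega_1+\omega_2\}\times\{1,2,\ldots\}
\]
as the index set. The points $p_\nu,q_\nu$ $(\nu\in I)$ are all distinct modulo $\Omega$. A finite subset $S\subset I$ is the same thing as a quadruple of partitions with distinct parts. We denote by $\deg S=\sum_{(\omega,j)\in S}j$ its total size, and by $A_S$ the product of $A_{\nu\mu}$ over all two-element subsets $\{\nu,\mu\}\subset S$. Our multiple series is
\begin{equation}\label{eq:E}
E_k(x)=\sum_{\deg S=k}A_S\prod_{\nu\in S}w_\nu(x)\qquad(k=0,1,2,\ldots).
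\end{equation}
Each $E_k$ is entire in $x$, and $E_0=1$. With $(x|y)=\sum_ax_ay_a$, we define
\begin{equation}\label{eq:tau}
\tau(x)=\tau(x;c,Q)=\sum_{k=0}^\infty Q^k\,[u(x)-k\delta]\,E_k(x),
\qquad u(x)=c+\frac{(x|x)}{2\delta}.
\end{equation}
Until Section 4, all series in $Q$ are formal.

The origin of this definition is the Cauchy determinant formula of Frobenius (\cite{KN}, Theorem 1.1). For the two sets of variables $p_\nu$ and $-q_\nu$ it gives
\[
\det\left(\frac{[u-p_\nu+q_\mu]}{[u]\,[p_\nu-q_\mu]}\right)_{\nu,\mu\in S}
=\frac{[u-\delta\deg S]}{[u]}\,\frac{A_S}{\prod_{(\omega,j)\in S}[j\delta]}.
\]
Hence \eqref{eq:tau} is the expansion into principal minors of
\[
\tau(x)=[u]\,\det(1+K),\qquad
K_{\nu\mu}=Q^j[j\delta]\,w_\nu(x)\,\frac{[u-p_\nu+q_\mu]}{[u]\,[p_\nu-q_\mu]},
\]
where $u=u(x)$. Here and below $j$ denotes the second component of $\nu$. Determinants of this shape describe solitons on an elliptic background, and we treat them by residue conditions, as is customary for Baker--Akhiezer functions (cf.\ \cite{Fay, Kr}).

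\begin{lem}\label{lem:Y}
For $v\in\C[[Q]]$ and $\beta_\nu\in\C\, Q^j$ $(\nu\in I)$, set
\[
Y(z)=\sum_{S}[z+v+\delta\deg S]\,A_S\prod_{\nu\in S}\beta_\nu\frac{[z-p_\nu]}{[z-q_\nu]}.
\]
Then $Y(z)$ has the same quasi-periodicity as $[z+v]$. Its poles are at most simple and lie in $q_\nu+\Omega$ $(\nu\in I)$, and
\[
\Res_{z=q_\nu}Y(z)=-[j\delta]\,\beta_\nu\,Y(p_\nu).
\]
\end{lem}

Indeed, the quasi-periodicity holds term by term, since $p_\nu-q_\nu=j\delta$. Only the sets $S\not\ni\nu$ contribute to $Y(p_\nu)$, and only the sets $S\cup\{\nu\}$ contribute to the residue. The corresponding terms match because
\[
A_{\nu\mu}\frac{[q_\nu-p_\mu]}{[q_\nu-q_\mu]}=\frac{[p_\nu-p_\mu]}{[p_\nu-q_\mu]} .
\]

\section{Duality transformation and $E_8$ symmetry}

Let $v_1,\ldots,v_8$ be the standard basis of $\C^8$, and put $\phi=\frac12(v_1+\cdots+v_8)$. The root lattice $P$ of type $E_8$ is generated by $\phi$ and the vectors $v_a+v_b$, $v_a-v_b$. Its Weyl group $W(E_8)$ is generated by the group $W(D_8)$ of permutations and even sign changes, together with the reflection
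\[
r_\phi(x)=(x_1-s,\ldots,x_8-s),\qquad s=\frac{x_1+\cdots+x_8}{4}.
\]
By \eqref{eq:br}, each term of \eqref{eq:E} is invariant under $W(D_8)$. The remaining reflection is a symmetry only of the whole sum.

\begin{thm}[Duality transformation]\label{thm:dual}
For $k=0,1,2,\ldots$ and $4s=x_1+\cdots+x_8$, we have
\[
E_k(x_1,\ldots,x_8)=E_k(x_1-s,\ldots,x_8-s).
\]
Consequently, $E_k(x)$ and $\tau(x)$ are invariant under $W(E_8)$.
\end{thm}

For the proof we encode all the $E_k(x)$ in the multiplier of one quasi-periodic function. We then construct a difference operator which carries $x$ to $r_\phi(x)$ and preserves this multiplier.

\subsection*{\normalsize Bloch functions}

Since $\sigma'(0)=1$, there is a unique series $\gamma=\gamma(x;Q)=\sum_{k\ge1}\gamma_k(x)Q^k$ such that
\begin{equation}\label{eq:gamma}
\sum_{k=0}^\infty Q^k\,[\gamma-k\delta]\,E_k(x)=0 .
\end{equation}
A series $\psi(z)=1+\sum_{k\ge1}\psi_k(z)Q^k$ with meromorphic coefficients will be called a {\em Bloch function for $x$ with exponent} $\alpha\in Q\,\C[[Q]]$ if it satisfies the following conditions.
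\begin{itemize}
\item[(B1)] $\psi(z+\omega)=e^{-\eta_\omega\alpha}\psi(z)$ for all $\omega\in\Omega$.
\item[(B2)] The poles of $\psi$ are at most simple and lie at the points $q_{\omega,j}$ $(\omega\in\Omega,\ j\ge1)$.
\item[(B3)] $\Res_{z=q_\nu}\psi(z)=-Q^j[j\delta]\,w_\nu(x)\,\psi(p_\nu)$ for all $\nu=(\omega,j)$.
\end{itemize}
In view of (B1), it is enough to require (B3) for $\nu\in I$.

\begin{lem}\label{lem:Bloch}
Bloch functions for $x$ exist, and each of them has exponent $\gamma(x;Q)$.
\end{lem}

To construct one, take a generic point $z_0$ and apply Lemma \ref{lem:Y} with
\[
v=-z_0-\gamma,\qquad \beta_\nu=Q^jw_\nu(x)\frac{[z_0-q_\nu]}{[z_0-p_\nu]}.
\]
Then $Y(z_0)=0$ by \eqref{eq:gamma}, so that $\psi(z)=Y(z)/[z-z_0]$ satisfies (B1)--(B3) with $\alpha=\gamma$.

Next let $\psi,\widetilde\psi$ be two Bloch functions for $x$, with exponents $\alpha,\widetilde\alpha$. After multiplying by elements of $1+Q\,\C[[Q]]$, we may assume that both take the value $1$ at $z_0$. Suppose that $\psi\equiv\widetilde\psi$ and $\alpha\equiv\widetilde\alpha$ modulo $Q^k$. Then $\chi=\psi_k-\widetilde\psi_k$ is entire by (B2) and (B3), while (B1) gives
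\[
\chi(z+\omega)-\chi(z)=-\eta_\omega(\alpha_k-\widetilde\alpha_k).
\]
Thus $\chi'$ is an entire elliptic function, hence a constant, and $\chi'\omega=-\eta_\omega(\alpha_k-\widetilde\alpha_k)$ for all $\omega$. The Legendre relation forces $\alpha_k=\widetilde\alpha_k$ and $\chi'=0$. Since $\chi(z_0)=0$, we get $\chi=0$, and the lemma follows by induction.

\subsection*{\normalsize An intertwining operator}

We assume that $2s\notin\Omega+\Z\delta$, and introduce
\[
U_k(z;x)=\prod_{a=1}^8[x_a+z+\delta/2]_k,\qquad
G_k(z)=\frac{[-2s]_k}{[\delta]_k\,[2z+2s+\delta]_k\,[2z+k\delta]_k}.
\]
By \eqref{eq:qp} and $x_1+\cdots+x_8=4s$, we have
\begin{align}
G_k(z+\omega/2)&=e^{-k\eta_\omega(4z+2s+2k\delta+\omega)}\,G_k(z),\label{eq:Gq}\\
U_k(z+\omega;x)&=e^{2k\eta_\omega(4z+2s+2k\delta+2\omega)}\,U_k(z;x).\notag
\end{align}
In particular, $G_k(z)U_k(z;x)$ is an elliptic function of $z$. Note also that
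\begin{equation}\label{eq:U}
U_{k+j}(z;x)=U_k(z;x)\,U_j(z+k\delta;x),\qquad U_k(z;x)=U_k(z+s;r_\phi x).
\end{equation}
Since $\Pi_\nu(x)=e^{-j\eta_\omega(2s+\omega)}U_j(q_\nu;x)$, condition (B3) can be rewritten as
\begin{equation}\label{eq:B3}
\begin{gathered}
\Res_{z=q_\nu}\psi(z)=(-Q)^j\,b_\nu(s)\,U_j(q_\nu;x)\,\psi(p_\nu),\\
b_\nu(s)=\frac{(-1)^{j-1}e^{-j\eta_\omega(2s+\omega)}}{2\,[\delta]_{j-1}[\delta]_j}.
\end{gathered}
\end{equation}
The same constants $b_\nu$ govern both families of poles of the $G_k$.

\begin{lem}\label{lem:G}
For $k\ge0$ and $\nu=(\omega,j)$, we have
\begin{align}
\Res_{z=q_\nu-k\delta}G_{k+j}(z)&=-\,b_\nu(s)\,G_k(q_\nu-k\delta),\label{eq:G1}\\
\Res_{z=q_\nu-s}G_{k+j}(z)&=b_\nu(-s)\,G_k(p_\nu-s).\label{eq:G2}
\end{align}
\end{lem}

We first check these formulas for $\omega=0$, writing $l=k+j$. At the point $2z=-(k+l)\delta$ we have
\begin{gather*}
[2z+k\delta]_k=(-1)^k\frac{[\delta]_l}{[\delta]_j},\qquad
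\Res\frac1{[2z+l\delta]_l}=\frac{(-1)^k}{2[\delta]_k[\delta]_{j-1}},\\
\frac{[2z+2s+\delta]_l}{[2z+2s+\delta]_k}=(-1)^j\frac{[-2s]_l}{[-2s]_k},
\end{gather*}
and these give \eqref{eq:G1}. Formula \eqref{eq:G2} follows by comparing
\begin{align*}
\Res_{z=-j\delta/2-s}G_l(z)&=\frac{(-1)^{j-1}[-2s]_l}{2[\delta]_l[\delta]_{j-1}[\delta]_k[-2s+k\delta]_l},\\
G_k(j\delta/2-s)&=\frac{[\delta]_j[-2s]_k}{[\delta]_k[\delta]_l[-2s+l\delta]_k},
\end{align*}
since $[-2s]_l[-2s+l\delta]_k=[-2s]_k[-2s+k\delta]_l$. Now translate all the points by $\omega/2$. By \eqref{eq:Gq}, the ratio of the residue of $G_l$ to the value of $G_k$ is multiplied by $e^{-j\eta_\omega(2s+\omega)}$ in the first case, and by $e^{-j\eta_\omega(-2s+\omega)}$ in the second. This proves the lemma.

\begin{prop}\label{prop:int}
Let $\psi$ be a Bloch function for $x$, and define $\psi^\vee$ by
\begin{equation}\label{eq:int}
\psi^\vee(z+s)=\sum_{k=0}^\infty(-Q)^k\,G_k(z)\,U_k(z;x)\,\psi(z+k\delta).
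\end{equation}
Then $\psi^\vee$ is a Bloch function for $r_\phi x$ with the same exponent.
\end{prop}

The constant term of $\psi^\vee$ is $1$, and (B1) holds because $G_kU_k$ is elliptic. The possible poles on the right of \eqref{eq:int} form two disjoint families,
\[
2z=\omega-n\delta\quad(n\ge1)\qquad\mbox{and}\qquad z+s=q_{\omega,j}\quad(j\ge1).
\]

Consider a point $z$ of the first family. The factor $\psi(z+k\delta)$ can have a pole there only if $k<n/2$, and $G_k$ only if $n/2<k\le n$. These poles are simple. We pair the term of index $k<n/2$ with that of index $l=n-k$, and put $\nu=(\omega,l-k)$. Then $z+k\delta=q_\nu$ and $z+l\delta=p_\nu$. By \eqref{eq:U} and \eqref{eq:B3}, the two residues add up to
\[
(-Q)^l\,U_l(z;x)\,\psi(p_\nu)\,\big(b_\nu(s)G_k(z)+\Res G_l\big),
\]
which is zero by \eqref{eq:G1}. Hence $\psi^\vee$ satisfies (B2).

At $z=q_\nu-s$, only the terms of index $k+j$ with $k\ge0$ have a pole. By \eqref{eq:G2} and \eqref{eq:U}, the sum of their residues is
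\begin{align*}
&(-Q)^jb_\nu(-s)\,U_j(q_\nu-s;x)\sum_{k=0}^\infty(-Q)^kG_k(p_\nu-s)\,U_k(p_\nu-s;x)\,\psi(p_\nu-s+k\delta)\\
&\qquad=(-Q)^jb_\nu(-s)\,U_j(q_\nu;r_\phi x)\,\psi^\vee(p_\nu).
\end{align*}
The coordinates of $r_\phi x$ add up to $-4s$, so this is condition \eqref{eq:B3} for $r_\phi x$. The proposition is proved.

\medskip
Lemma \ref{lem:Bloch} and Proposition \ref{prop:int} show that $\gamma(x;Q)=\gamma(r_\phi x;Q)$. Subtracting the two equations \eqref{eq:gamma}, we find
\[
\sum_{k\ge1}Q^k\,[\gamma-k\delta]\,\big(E_k(x)-E_k(r_\phi x)\big)=0 .
\]
As $\gamma=O(Q)$ and $[k\delta]\neq0$, induction on $k$ gives $E_k(x)=E_k(r_\phi x)$. The restriction on $s$ is removed by continuity, and Theorem \ref{thm:dual} is established.

\begin{rem}\rm
Up to a Gaussian factor and a constant, $E_1(x)$ is the theta function $\frac12\sum_{r=1}^4\prod_a\vartheta_r(x_a)$ of the lattice $E_8$, so the case $k=1$ is classical. The coefficients $G_k$ were suggested by the expansion of the Bessel function $t^{\mu-\nu}J_\nu(t)$ in terms of the $J_{\mu+2k}(t)$ (\cite{Wa}, Chapter V). In this analogy, (B3) corresponds to $J_{-j}=(-1)^jJ_j$.
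\end{rem}

\section{Passage to the bilinear equations}

The bilinear form of the elliptic Painlev\'e equation is due to Ohta, Ramani and Grammaticos \cite{ORG}; we use the formulation of \cite{No}. A {\em frame} is an orthonormal triple $(a_1,a_2,a_3)$ such that all the vectors $a_i+a_l$ and $a_i-a_l$ $(1\le i,l\le3)$ belong to $P$.

\begin{thm}\label{thm:Hirota}
For every frame $(a_1,a_2,a_3)$, the series \eqref{eq:tau} satisfies
\begin{equation}\label{eq:Hirota}
\begin{split}
[(a_2\pm a_3|x)]\,\tau(x\pm a_1\delta)&+[(a_3\pm a_1|x)]\,\tau(x\pm a_2\delta)\\
&+[(a_1\pm a_2|x)]\,\tau(x\pm a_3\delta)=0 .
\end{split}
\end{equation}
\end{thm}

We first reduce the proof to a single frame. Equation \eqref{eq:Hirota} is not affected by permutations and sign changes of the $a_i$. The group $W(E_8)$ is transitive on the vectors of $P$ of squared length $4$ (\cite{CS}, Chapter 4), so any frame can be moved to one with $a_1=v_1$. Then $a_1+a_2$ and $a_1+a_3$ are roots with first coordinate $1$, and hence $a_2,a_3$ are basis vectors up to sign. Thus all frames are equivalent under $W(E_8)$, up to signs. By Theorem \ref{thm:dual}, it suffices to treat
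\begin{gather*}
a_1=\tfrac12(v_1+v_2-v_3-v_4),\qquad a_2=\tfrac12(v_1-v_2+v_3-v_4),\\
a_3=\tfrac12(v_1-v_2-v_3+v_4).
\end{gather*}

We may assume that $x$ is generic. Put $y=x-\frac\delta2(v_1+v_2+v_3+v_4)$. The six arguments of $\tau$ in \eqref{eq:Hirota} are $y+(v_i+v_l)\delta$ for $1\le i<l\le4$. Passing from $y$ to such a point increases $u$ by $x_i+x_l$ and multiplies $w_\nu$ by
\[
e^{-j\eta_\omega\delta}\,\frac{[x_i+p_\nu][x_l+p_\nu]}{[x_i+q_\nu][x_l+q_\nu]} .
\]
Hence, with $z_i=-x_i$, we have $[x_i-x_l]\,\tau(y+(v_i+v_l)\delta)=M(z_i,z_l)$ for the skew-symmetric function
\begin{align*}
M(z,z')={}&[z-z']\sum_S[z+z'-u(y)+\delta\deg S]\,A_S\\
&\qquad\cdot\prod_{\nu\in S}Q^je^{-j\eta_\omega\delta}w_\nu(y)\frac{[z-p_\nu][z'-p_\nu]}{[z-q_\nu][z'-q_\nu]} .
\end{align*}
The left-hand side of \eqref{eq:Hirota} is therefore the value at $z=z_1$ of
\[
L(z)=M(z,z_2)M(z_3,z_4)+M(z,z_3)M(z_4,z_2)+M(z,z_4)M(z_2,z_3).
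\]

By Lemma \ref{lem:Y}, $M(z,z')$ has the quasi-periodicity of $[z][z-u(y)]$ in $z$. Its poles are at most simple and lie in $q_\nu+\Omega$, with
\[
\Res_{z=q_\nu}M(z,z')=-Q^j[j\delta]\,e^{-j\eta_\omega\delta}w_\nu(y)\,M(p_\nu,z').
\]
These conditions do not depend on $z'$, so $L(z)$ satisfies them as well. Suppose that $L\ne0$. Since $j\ge1$, its lowest nonzero coefficient in $Q$ is entire, and so has exactly two zeros modulo $\Omega$. But $L$ vanishes at $z_2,z_3,z_4$ by skew-symmetry. Hence $L=0$, which proves Theorem \ref{thm:Hirota}.

\section{Convergence of the $\tau$-function}

For $z=z_1\omega_1+z_2\omega_2$ with $z_1,z_2\in\R$, we measure the distance to the lattice by $d(z)=\max_i\dist(z_i,\Z)$. Our arithmetic condition is
\begin{equation}\label{eq:cond}
d(n\delta)\ge\theta^{\,n}\quad(n=1,2,\ldots)\qquad\mbox{for some }\theta>0 .
\end{equation}
It holds for almost every $\delta$, and in particular for every Diophantine $\delta$. The following lemma is a two-dimensional version of a result of Hardy and Littlewood \cite{HL}.

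\begin{lem}\label{lem:HL}
Condition \eqref{eq:cond} implies $\prod_{n=1}^m d(n\delta)\ge(4\pi)^{-6m}\theta^m$ for all $m\ge1$.
\end{lem}

To see this, write $\delta=\delta_1\omega_1+\delta_2\omega_2$. By Dirichlet's theorem there are reduced fractions $l_i/m_i$ with $m_i\le2m$ and $|\delta_i-l_i/m_i|\le1/(2mm_i)$ for $i=1,2$. If $n\le m$ is not divisible by $m_i$, then $d(n\delta)\ge\frac12\dist(nl_i/m_i,\Z)$. Over a complete set of nonzero residues modulo $m_i$, the product of these lower bounds is at least $(4\pi)^{-m_i}$, because $\prod_{l=1}^{m_i-1}2\sin(\pi l/m_i)=m_i$. All the factors are less than $1$, and $m_i\lceil m/m_i\rceil\le3m$. Hence the integers $n\le m$ not divisible by $N={\rm lcm}(m_1,m_2)$ contribute at least $(4\pi)^{-6m}$ in total.

For the multiples $n\le m$ of $N$, we have $\dist(n\delta_i,\Z)=n|\delta_i-l_i/m_i|$, so that $d(n\delta)\ge d(N\delta)\ge\theta^N$. There are at most $m/N$ of them, and the lemma follows.

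\medskip
Next we separate off the growth of the sigma function. Define a real bilinear form on $\C$ by $H(\omega,z)=\frac12{\rm Re}(\eta_\omega z)$ for $\omega\in\Omega$. It is symmetric by the Legendre relation, and we write $H(z)=H(z,z)$. The function $\|z\|=|[z]|\,e^{-H(z)}$ is $\Omega$-periodic, and lies between two positive constant multiples of $d(z)$. Moreover,
\[
|\br z_\omega|=\|z+\omega/2\|\,e^{H(z)} .
\]
Let $\|w_\nu\|$ and $\|A_{\nu\mu}\|$ be obtained from \eqref{eq:w} by replacing each $[z]$ by $\|z\|$ and each $\br z_\omega$ by $\|z+\omega/2\|$. Put $H_8(x)=\sum_aH(x_a)$. Since
\[
8\sum_{i=1}^j\Big(i-\frac{j+1}2\Big)^2-2\sum_{i=1}^ji^2=-j(j+1),
\]
we obtain, for $\mu=(\omega',j')$,
\begin{equation}\label{eq:norm}
|w_\nu|=\|w_\nu\|\,e^{jH_8(x)-j(j+1)H(\delta)},\qquad
|A_{\nu\mu}|=\|A_{\nu\mu}\|\,e^{-2jj'H(\delta)} .
\end{equation}
Thus all terms of $E_k$ carry the same exponential factor $e^{kH_8(x)-k(k+1)H(\delta)}$. Its part quadratic in $k$ cancels against that of $[u-k\delta]$. The remaining exponent is $H(u)+k\rho-kH(\delta)$, where
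\[
\rho=\rho(x,c)=H_8(x)-2H(u(x),\delta).
\]

Assume \eqref{eq:cond}, and let $C$ denote constants depending only on $\Omega$ and $\delta$. Lemma \ref{lem:HL} gives $\|w_\nu\|\le C^j$. From $d(z)\ge\frac12d(2z)$ we get
\begin{equation}\label{eq:Abound}
\|A_{\nu\mu}\|\le C\,d((j+j')\delta)^{-2}.
\end{equation}
Arrange the elements of $S$ so that $j$ is nondecreasing. Among the elements $\mu$ preceding $\nu$, each value $j'\le j$ occurs at most four times. Hence the product of $\|A_{\nu\mu}\|$ over these $\mu$ is at most $C^j\prod_{n\le 2j}d(n\delta)^{-8}$, which again has a bound of the form $C^j$. The number of sets $S$ of degree $k$ is at most $C^k$. Altogether,
\[
\big|Q^k[u-k\delta]E_k(x)\big|\le C\,e^{H(u)}\big(C\,|Q|\,e^{\rho}\big)^k .
\]

Finally, let $\lambda\in\R^8$. Under $x\mapsto x+\lambda\delta$, both $H_8(x)$ and $2H(u(x),\delta)$ increase by $2H((\lambda|x),\delta)+(\lambda|\lambda)H(\delta)$. Both are invariant under real orthogonal transformations of $x$. We have thus proved the following.

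\begin{thm}\label{thm:conv}
Under condition \eqref{eq:cond}, there is $R>0$, depending only on $\Omega$ and $\delta$, such that \eqref{eq:tau} converges absolutely and locally uniformly on the domain
\[
\{(x,c,Q)\in\C^{10}\ |\ \ |Q|\,e^{\rho(x,c)}<R\}.
\]
The function $\rho$ is invariant under $W(E_8)$ and under translations of $x$ by $\R^8\delta$. In particular, the same constants $(c,Q)$ give a solution of \eqref{eq:Hirota} on the whole lattice $x+P\delta$.
\end{thm}

\section{General solutions of the elliptic Painlev\'e equation}

\subsection*{\normalsize The birational Weyl group action}

We recall the equation from \cite{Sa, KNY}. For $y\in\C^8$, put
\[
\kappa=\frac{y_1+\cdots+y_8+\delta}{4},\qquad y^*=(y_1-\kappa,\ldots,y_8-\kappa).
\]
The permutations of the coordinates and the two involutions
\[
y\mapsto y^*,\qquad y\mapsto\widetilde y=(-y_2,-y_1,y_3,\ldots,y_8)
\]
generate the affine Weyl group $W=W(E_8^{(1)})$. We call $y$ {\em generic} if, at every point of its $W$-orbit, none of
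\[
2\kappa,\qquad y_i-y_l\ \ (i\ne l),\qquad y_i+y_l,\quad y_i^*+y_l^*\ \ (\mbox{all }i,l)
\]
lies in $\Omega$. This excludes countably many hyperplanes. For generic $y$, the map
\[
t\mapsto(f,g)=(\wp(t),\wp(t-\kappa))
\]
embeds $\C/\Omega$ in $\mathbb P^1\times\mathbb P^1$. The {\em space of initial values} $X_y$ is the blowup of $\mathbb P^1\times\mathbb P^1$ at the eight points $t=y_i$. We denote by $C_y\subset X_y$ the proper transform of the curve.

The group $W$ acts birationally on $(y;f,g)$ as follows. The permutations fix $f$ and $g$, and $y\mapsto y^*$ exchanges them. The involution $y\mapsto\widetilde y$ fixes $f$ and replaces $g$ by $\widetilde g$, where
\begin{equation}\label{eq:Cremona}
\frac{\ell(\widetilde y_1^{\,*},\widetilde g)}{\ell(\widetilde y_2^{\,*},\widetilde g)}
=\frac{\ell(y_2,f)\,\ell(y_1^*,g)}{\ell(y_1,f)\,\ell(y_2^*,g)},
\qquad \ell(z,f)=[z]^2(\wp(z)-f).
\end{equation}
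Here $\widetilde y^{\,*}$ means $(\widetilde y)^*$. This is the elementary transformation centered at the first two points, normalized to preserve the parameter $t$ of the curve. Each $w\in W$ induces an isomorphism $X_y\to X_{wy}$. The elliptic Painlev\'e equation is the action of the translations in $W$. It is therefore solved by any family $(f(y),g(y))$ on a $W$-orbit which is compatible with the generators above.

\subsection*{\normalsize Solutions in terms of $\tau$}

We write $\tau_i^+(y)=\tau(y+v_i\delta)$ and $\tau_i^-(y)=\tau(y-v_i\delta)$. Let $\Theta$ be the space spanned by $[z]^2$ and $[z]^2\wp(z)$; it contains $[z\pm a]$ for every $a$. Consider the $\Theta$-valued series
\[
F(z;y)=\frac{[z\pm y_2]\,\tau_1^+(y)\tau_1^-(y)-[z\pm y_1]\,\tau_2^+(y)\tau_2^-(y)}{[y_1\pm y_2]} .
\]
Theorem \ref{thm:Hirota} for the frames $(v_1,v_2,v_i)$ shows that
\begin{equation}\label{eq:F}
F(y_i;y)=\tau_i^+(y)\,\tau_i^-(y)\qquad(i=1,\ldots,8).
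\end{equation}
An element of $\Theta$ is even and is determined by any two of these values. Hence $F(z;y)$ is $W(D_8)$-invariant in $y$. We define $f(y)$ by requiring $F(z;y)$ to be proportional to $\ell(z,f(y))$, and we let $g(y)$ be its value at $y^*$:
\begin{equation}\label{eq:fg}
\frac{\ell(y_1,f(y))}{\ell(y_2,f(y))}
=\frac{\tau(y+v_1\delta)\,\tau(y-v_1\delta)}{\tau(y+v_2\delta)\,\tau(y-v_2\delta)},
\qquad g(y)=f(y^*).
\end{equation}

This pair transforms correctly under the permutations and under $y\mapsto y^*$, and $f(\widetilde y)=f(y)$. It remains to check \eqref{eq:Cremona}. Since $r_\phi y^*=y+\phi\delta/2$ and $r_\phi v_i=v_i-\phi/2$, the duality transformation gives
\begin{equation}\label{eq:star}
\tau_i^+(y^*)=\tau_i^+(y),\qquad \tau_i^-(y^*)=\tau(y+(\phi-v_i)\delta).
\end{equation}
The reflection $y\mapsto\widetilde y$ exchanges $v_1$ with $-v_2$, and fixes $\phi-v_1$ and $\phi-v_2$. Therefore
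\[
F(\widetilde y_1^{\,*};\widetilde y^{\,*})=\tau_2^-(y)\,\tau_1^-(y^*),\qquad
F(\widetilde y_2^{\,*};\widetilde y^{\,*})=\tau_1^-(y)\,\tau_2^-(y^*).
\]
By \eqref{eq:F} and \eqref{eq:star}, the ratio of these two expressions is the right-hand side of \eqref{eq:Cremona}. We obtain

\begin{thm}\label{thm:sol}
For generic $y$, the functions $f,g$ defined by \eqref{eq:tau} and \eqref{eq:fg} solve the el\-lip\-tic Painlev\'e equation on the orbit $Wy$, identically in $(c,Q)$.
\end{thm}

\subsection*{\normalsize The two constants of integration}

By \eqref{eq:qp}, the substitution
\begin{equation}\label{eq:deck}
(c,Q)\mapsto(c+\omega,\ e^{\eta_\omega\delta}Q)\qquad(\omega\in\Omega)
\end{equation}
multiplies $\tau(x)$ by $\epsilon_\omega e^{\eta_\omega(u(x)+\omega/2)}$, and so leaves $f$ and $g$ unchanged. The quotient $\mathcal N$ of $\C^2$ by these substitutions is a line bundle over $\C/\Omega$. The quantity $|Q|e^{\rho(y,c)}$ is a norm on its fibers, and by Theorem \ref{thm:conv} it does not change when $y$ moves in a $W$-orbit.

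\begin{thm}[General solutions]\label{thm:gen}
Suppose that $\delta$ satisfies \eqref{eq:cond} and that $y$ is generic. Then, for some $R_y>0$, the map $(c,Q)\mapsto(f(y),g(y))$ induces a biholomorphism $\Phi_y$ from
\[
\{(c,Q)\in\mathcal N\ |\ \ |Q|\,e^{\rho(y,c)}<R_y\}
\]
onto an open neighborhood of $C_y$ in $X_y$. Every solution of the elliptic Painlev\'e equation with initial value in this neighborhood is given on the whole orbit $Wy$ by \eqref{eq:fg}, for a unique point $(c,Q)$ of this domain.
\end{thm}

For the proof we compute the Jacobian along $Q=0$. In place of $c$ we use the variable $t=-u(y)-\delta/2$. Since $u(y^*)=u(y)+\kappa$, the corresponding variable for $y^*$ is $t-\kappa$. At $Q=0$ we have $\tau_i^+(y)=-[t-y_i]$ and $\tau_i^-(y)=-[t+y_i]$. To first order,
\begin{equation}\label{eq:F1}
\begin{gathered}
F(z;y)=[t\pm z]+Q\sum_{\omega\in\Omega/2\Omega}w_{\omega,1}(y)\big(Z_\omega(z)+Z_\omega(-z)\big)+O(Q^2),\\
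Z_\omega(z)=[t-z+\delta]\,[t+z]\,\frac{\br{z+\delta}_\omega}{\br z_\omega}.
\end{gathered}
\end{equation}
In fact, \eqref{eq:F1} holds at $z=y_i$ by \eqref{eq:F}, so we need only check that the function $Z_\omega(z)+Z_\omega(-z)$ lies in $\Theta$. Its quotient by $[z]^2$ is an even elliptic function, and thus has even order at each half period. Hence its possible simple pole at $\omega/2$ is absent, as required.

The leading term $[t\pm z]$ is a nonzero element of $\Theta$ for every $t$. Thus $(f,g)$ is a holomorphic map to $\mathbb P^1\times\mathbb P^1$ near $Q=0$. Locating the zero of \eqref{eq:F1} near $z=t$, we find for generic $t$
\[
f=\wp\big(t+Q\,\zeta(t;y)\big)+O(Q^2),\quad
g=\wp\big(t-\kappa+Q\,\zeta(t-\kappa;y^*)\big)+O(Q^2),
\]
where
\[
\zeta(t;y)=[\delta]\sum_{\omega\in\Omega/2\Omega}w_{\omega,1}(y)\frac{\br{t+\delta}_\omega}{\br t_\omega}.
\]
It follows that
\[
\frac{\partial(f,g)}{\partial(t,Q)}\Big|_{Q=0}=\wp'(t)\,\wp'(t-\kappa)\,\big(\zeta(t-\kappa;y^*)-\zeta(t;y)\big).
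\]
The last factor has constant multipliers. By genericity, $w_{\omega,1}(y)$ and $w_{\omega,1}(y^*)$ are nonzero and $2\kappa\notin\Omega$. Hence this factor has exactly eight poles modulo $\Omega$, all simple, and so it has eight zeros. Its poles are the ramification points of $\wp(t)$ and $\wp(t-\kappa)$. When local coordinates are used on $\mathbb P^1\times\mathbb P^1$, they cancel the zeros of the first two factors. Thus the Jacobian has exactly eight zeros on the zero section of $\mathcal N$, counted with multiplicity.

Now look near $(t,Q)=(y_i,0)$. For a generic constant $z_0$, the functions
\[
\xi_1=\frac{F(y_i;y)}{F(z_0;y)},\qquad \xi_2=\frac{F(y_i^*;y^*)}{F(z_0;y^*)}
\]
are the pullbacks of local coordinates centered at the $i$-th point of the blowup. By \eqref{eq:F} and \eqref{eq:star}, each of them is $\tau_i^+(y)$ times a unit. Hence the map lifts to $X_y$, with coordinates $(\xi_1,\xi_2/\xi_1)$, and
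\[
d\xi_1\wedge d\xi_2=\xi_1\,d\xi_1\wedge d(\xi_2/\xi_1).
\]
The factor $\xi_1$ has a simple zero at $t=y_i$ on $Q=0$. For $i=1,\ldots,8$ this accounts for all eight zeros, so the Jacobian of the lifted map $\Phi_y$ vanishes nowhere on the zero section. Since $\Phi_y$ maps this compact curve isomorphically onto $C_y$, it is biholomorphic on a neighborhood of it.

Finally, take $R_y\le R$. By Theorem \ref{thm:conv}, the functions $f(wy),g(wy)$ are meromorphic on the same connected domain for all $w\in W$. By Theorem \ref{thm:sol} they represent the holomorphic map $w\circ\Phi_y$; in particular, any indeterminacy in \eqref{eq:fg} is removable. This proves Theorem \ref{thm:gen}.

\begin{rem}\label{rem:formal}\rm
Condition \eqref{eq:cond} was used only for convergence. Without it, the same computation shows that $\Phi_y$ is an isomorphism from the formal neighborhood of the zero section of $\mathcal N$ to the formal neighborhood of $C_y$. In particular, $\mathcal N$ is the normal bundle of $C_y$. The $i$-th exceptional curve has the equation $\tau_i^+(y)=0$.
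\end{rem}

\section{Necessity of the arithmetic condition}

We say that $C_y$ has a {\em linear neighborhood} if some neighborhood of it in $X_y$ is biholomorphic to a neighborhood of the zero section in its normal bundle, with $C_y$ corresponding to the zero section. Theorem \ref{thm:gen} provides such a neighborhood under \eqref{eq:cond}. In this section we prove the converse.

\begin{thm}\label{thm:div}
Suppose that $\delta\notin\mathbb Q\omega_1+\mathbb Q\omega_2$ does not satisfy \eqref{eq:cond}. Then:
\begin{itemize}
\item[\rm(1)] for almost every $x$, the formal zero $\gamma(x;Q)$ of the $\tau$-function, defined by \eqref{eq:gamma}, has radius of convergence zero;
\item[\rm(2)] for almost every $y$, the curve $C_y$ has no linear neighborhood.
\end{itemize}
\end{thm}

By assumption, there are pairs $(n,\lambda)$ with $n\ge1$ and $\lambda\in\Omega$ for which $|n\delta-\lambda|^{1/n}$ is arbitrarily small. We may assume that $\delta_0=\lambda/n$ has exact order $n$ modulo $\Omega$, since cancelling a common divisor only decreases this quantity. Along such a sequence, $n\to\infty$ and $\delta_0\to\delta$. Below, $C$ denotes constants independent of $(n,\lambda)$.

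For the moment we let $\delta$ vary in the disc $\Delta=\{|\delta-\delta_0|\le r_0/n^2\}$, and put $h=n\delta-\lambda$. The constant $r_0$, depending only on $\Omega$, is chosen so small that
\begin{equation}\label{eq:disc}
d(l\delta)\ge\frac1{2n}\ \ \mbox{on }\Delta\quad(0<l<n),\qquad
d(n\delta)\ge\frac{|h|}{C}\ \ \mbox{on }\Delta .
\end{equation}
In particular, $d(n\delta)\ge1/(Cn)$ on $\partial\Delta$. The functions $E_1,\ldots,E_{n-1}$ and $h^2E_n$ are holomorphic on $\C^8\times\Delta$.

\subsection*{\normalsize The double pole of $E_n$}

The terms of $E_n$ which are singular at $\delta_0$ come from the sets $\{(\omega,n)\}$ and $\{(\omega,j),(\omega+\lambda,j')\}$ with $j+j'=n$. The two elements of the latter set are distinct, because $\lambda\notin2\Omega$ when $n$ is even. For such a pair, $h^2A_{\nu\mu}$ tends to $-4[j\delta_0][j'\delta_0]/\sigma'(\lambda)$. At $\delta=\delta_0$, formula \eqref{eq:qp} gives $\sigma'(\lambda)=\epsilon_\lambda e^{\eta_\lambda\lambda/2}$ and
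\[
[\delta]_j[\delta]_{j-1}[\delta]_{j'}[\delta]_{j'-1}=-\epsilon_\lambda\, e^{\eta_\lambda(\lambda/2-jj'\delta)}\,[\delta]_{n-1}^2 .
\]
Putting $\Pi_{\omega,0}=1$, we therefore have, at $\delta=\delta_0$,
\begin{equation}\label{eq:pole}
\begin{gathered}
h^2E_n=\frac{1}{2\sigma'(\lambda)^2[\delta]_{n-1}^2}\sum_{\omega\in\Omega/2\Omega}\ \sum_{j=1}^nT_{\omega,j},\\
T_{\omega,j}=e^{\eta_\lambda j(n-j)\delta}\,\Pi_{\omega,j}\,\Pi_{\omega+\lambda,n-j}.
\end{gathered}
\end{equation}

Clearly $T_{\omega,j}=T_{\omega+\lambda,n-j}$. We also have $T_{\omega,j+2}=T_{\omega,j}$ for $0\le j\le n-2$. To see this, apply the identity
\[
\br{z\pm(\lambda/2-b)}_{\omega+\lambda}
=\epsilon_\lambda\,e^{(\eta_\lambda\omega-\eta_\omega\lambda)/4}\,e^{\eta_\lambda(\lambda/4-b)}\,\br{z\pm b}_\omega
\]
with $b=(j+1)\delta_0/2$ and $z=x_1,\ldots,x_8$. The eighth power of the prefactor is $e^{\eta_\lambda(2n-4j-4)\delta_0}$, which is exactly the change of the exponential in $T_{\omega,j}$.

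Let $\Gamma$ be the lattice $\Omega+\Z\delta_0$. Each $T_{\omega,j}$ is a nonzero constant times $\prod_a\chi(x_a)$, where $\chi$ has simple zeros precisely on the coset
\[
\tfrac12\big(\omega+(j+1)\delta_0\big)+\Gamma\ \subset\ \tfrac12\Gamma .
\]
The homomorphism $\Omega/2\Omega\times\Z/2\Z\to\Gamma/2\Gamma$ given by $(\omega,e)\mapsto\omega+e\delta_0$ is surjective, and its kernel has order two and is generated by $(\lambda,n)$. Hence the two relations above show that terms of \eqref{eq:pole} belonging to the same coset are equal.

Now let $x^0(\delta)\in\C^8$ be the point with coordinates
\[
\tfrac12(\omega+e\delta)\qquad(\omega=0,\omega_1,\omega_2,\omega_1+\omega_2;\ \ e=0,1).
\]
Each of the four cosets of $\Gamma$ in $\frac12\Gamma$ contains exactly two coordinates of $x^0(\delta_0)$. Let $a,b$ be the indices of the two which lie in the coset of $T_{0,n}=\Pi_{0,n}$. At $x^0(\delta_0)$, the derivative $\partial_{x_a}\partial_{x_b}$ annihilates all terms belonging to the other cosets. Thus, at $\delta=\delta_0$ and $x=x^0(\delta_0)$,
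\begin{equation}\label{eq:nocancel}
\big|\partial_{x_a}\partial_{x_b}(h^2E_n)\big|\ \ge\
\frac{|\partial_{x_a}\partial_{x_b}\Pi_{0,n}|}{2\,|\sigma'(\lambda)|^2\,|[\delta]_{n-1}|^2}.
\end{equation}

\subsection*{\normalsize Growth of the coefficients $\gamma_n$}

At $x=x^0(\delta)$, the $8j$ factors of $\Pi_{\omega,j}$ have the norms
\[
\|(\omega'+l\delta)/2\|\qquad(\omega'\in\Omega/2\Omega,\ \ 1-j\le l\le j).
\]
One of these is zero, so every $w_\nu$ vanishes at $x^0(\delta)$. By the duplication formula for $\sigma$, the product of the four norms with a given $l$ is a constant multiple of $\|l\delta\|$.

Equation \eqref{eq:gamma} gives
\begin{equation}\label{eq:gn}
\gamma_n=[n\delta]E_n-\sum_{k=1}^{n-1}[k\delta]\,\sigma'((n-k)\delta)\,E_kE_{n-k}+\cdots,
\end{equation}
where the omitted terms have degree at least three in $E_1,E_2,\ldots$. Hence only the terms of degree at most two in the $w_\nu$ contribute to
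\[
D(\delta)=(\partial_{x_a}\partial_{x_b}\gamma_n)(x^0(\delta)).
\]
There are $O(n)$ such terms, and $hD(\delta)$ is holomorphic on $\Delta$. We claim that
\begin{equation}\label{eq:D}
|hD|\ge C^{-n}\ \ \mbox{at }\delta_0,\qquad |hD|\le C^n\ \ \mbox{on }\Delta .
\end{equation}

At $\delta_0$, the value of $hD$ is $\sigma'(\lambda)\,\partial_{x_a}\partial_{x_b}(h^2E_n)$, and we use \eqref{eq:nocancel}. Exactly two factors of $\Pi_{0,n}$ vanish, one with $l=0$ and one with $l=n$. The derivatives fall on these, and $|\sigma'(z)|=e^{H(z)}$ for $z\in\Omega$. The factors with $0<|l|<n$ cancel the norms of the factors of $[\delta]_{n-1}^2$, up to a constant for each $l$. By \eqref{eq:norm}, the total exponential factor is $e^{nH_8(x^0)-nH(\delta_0)}$. This gives the first inequality.

For the second, let $\delta\in\partial\Delta$ and let $x$ lie in the polydisc of radius $1/n$ about $x^0(\delta)$. By \eqref{eq:disc}, each norm with $0<|l|\le n$ is at least $1/(Cn)$ at the center, and so grows by at most a constant factor on the polydisc. It follows that
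\[
\|w_\nu\|\le C^j/d(j\delta)\le C^{j+1}n\qquad(j\le n).
\]
By \eqref{eq:Abound}, $\|A_{\nu\mu}\|\le Cn^2$ for $j+j'\le n$. Moreover, $|[k\delta]|$ and $|\sigma'(k\delta)|$ are at most $C^ke^{k^2H(\delta)}$. In view of \eqref{eq:norm}, the sum of the contributing terms of \eqref{eq:gn} is bounded by $C^n$ on the polydisc. Cauchy's estimate in $x$ and the maximum principle in $\delta$ now give the second inequality.

We return to the given value of $\delta$. By \eqref{eq:D} and the Schwarz lemma, $hD(\delta)$ differs from its value at $\delta_0$ by at most $C^n|h|$. Since $|h|^{1/n}\to0$, we eventually have $|D(\delta)|\ge C^{-n}/|h|$. Therefore
\begin{equation}\label{eq:grow}
|D(\delta)|^{1/n}\to\infty
\end{equation}
along our sequence of pairs $(n,\lambda)$.

\subsection*{\normalsize From one point to almost every point}

We finish with a potential-theoretic argument of the kind used in \cite{PM}. By \eqref{eq:gamma}, $\gamma_n$ is a polynomial in the $E_k$ with coefficients independent of $x$. It is homogeneous of weight $n$ when $E_k$ is given weight $k$. Hence, by \eqref{eq:br}, the function $|\gamma_n(x)|e^{-nH_8(x)}$ is periodic under $(2\Omega)^8$. Let $m_n$ be its maximum. Cauchy's estimate and \eqref{eq:grow} give $m_n^{1/n}\to\infty$ along our sequence.

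The functions $\frac1n\log(|\gamma_n|/m_n)$ are plurisubharmonic and bounded above by $H_8$. Each attains this bound at some point of a fixed compact set. By the compactness theorem for subharmonic functions (\cite{Ho}, Theorem 3.2.12), a subsequence converges in $L^1_{\rm loc}$. A further subsequence then converges to a finite limit for almost every $x$. At such a point $|\gamma_n(x)|^{1/n}$ is unbounded, which proves (1).

For (2), let $y$ be generic and suppose that $C_y$ has a linear neighborhood. By Remark \ref{rem:formal}, there is then a biholomorphism $\Psi$ from a neighborhood of the zero section of $\mathcal N$ into $X_y$. Composing with an automorphism of $\mathcal N$, we may assume that $\Psi$ and $\Phi_y$ induce the same maps of the curve and of its normal bundle. The formal automorphism $\Psi^{-1}\circ\Phi_y$ has the form
\[
(c,Q)\mapsto\Big(c+\sum_{k\ge1}\varphi_k(c)Q^k,\ \ Q+\sum_{k\ge1}\chi_k(c)Q^{k+1}\Big)
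\]
with entire coefficients, and it commutes with \eqref{eq:deck}. Hence $\varphi_k$ and $\chi_k$ are multiplied by $e^{-k\eta_\omega\delta}$ under $c\mapsto c+\omega$. The elliptic function $\varphi_k(c)[c+k\delta]/[c]$ has at most one simple pole and vanishes at $c=-k\delta$, so $\varphi_k=0$. In the same way $\chi_k=0$.

Thus $\Phi_y=\Psi$ converges. The inverse image of the first exceptional curve is then an analytic curve transversal to $Q=0$. By Remark \ref{rem:formal}, its equation is $u(x)=\gamma(x;Q)$ with $x=y+v_1\delta$, so this series converges. By (1), that can happen only for $y$ in a set of measure zero. The proof of Theorem \ref{thm:div} is complete.

\end{document}
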